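\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The strong half-space theorem for recurrent minimal surfaces of $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that two recurrent minimal surfaces of $\R^3$ intersect unless they lie in parallel planes. Neither surface is assumed to be complete, proper or of bounded curvature. We also show that a non-flat recurrent minimal surface meets every complete minimal surface with subexponential area growth, and the closure of every stochastically complete one. The closure cannot be omitted: the complement of any properly embedded minimal surface contains a minimal disc which is complete and stochastically complete. Finally, we prove that complete embedded recurrent minimal surfaces are proper, whatever their topology, and that the plane and the helicoid are the only conformal minimal embeddings of $\C$, as conjectured by Fontenele and Xavier.
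\end{abstract}

\section{Introduction}

The strong half-space theorem of Hoffman and Meeks \cite{HM} asserts that two disjoint properly immersed minimal surfaces of $\R^3$ are parallel planes. Completeness cannot replace properness here, as shown by the examples of Jorge and Xavier \cite{JX} in a slab and of Nadirashvili \cite{Nad} in a ball. It can when the curvature is bounded. Building on Xavier's half-space theorem \cite{Xavier}, Bessa, Jorge and Oliveira-Filho \cite{BJO} and Rosenberg \cite{Rosenberg} reached the same conclusion for two complete minimal surfaces with bounded curvature, and \cite[Cor.1.4]{BJO} covers the mixed case.

A third class of surfaces is singled out by Brownian motion. Using a coupling method, Neel \cite[Thm.5.1]{Neel} showed that a non-flat recurrent minimal surface is at distance zero from every stochastically complete one. Bessa, Jorge and Pessoa obtained an actual intersection under a curvature bound.

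\begin{theorem}[Thm.1.1 of \cite{BJP}]\label{thm:BJP}
A recurrent minimal surface and a complete minimal surface with bounded curvature, immersed in $\R^3$, can be disjoint only if they lie in parallel planes.
\end{theorem}

Forstneri\v{c} \cite{For} extended the embedded case to other domains and dimensions, and asked whether a minimal surface parametrized by $\C$ can avoid a properly embedded one with unbounded curvature. Recently, Colding and Minicozzi \cite[Cor.0.5]{CM26} proved that the square root of the distance to a \emph{proper} minimal surface is superharmonic on any minimal surface disjoint from it. Their inequality readily gives Theorem \ref{thm:BJP} with properness in place of bounded curvature, and hence a negative answer to that question.

In all these intersection theorems one of the surfaces is proper or has bounded curvature, and acts as a barrier for the other. Our main result requires no such surface.

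\begin{theorem}\label{thm:main}
Let $M$ and $N$ be recurrent minimal surfaces immersed in $\R^3$. Then $M\cap N\neq\emptyset$ unless they lie in parallel planes.
\end{theorem}

Throughout, surfaces are connected and have no boundary, but they need not be complete or orientable. We denote the immersions by $\varphi\colon M\to\R^3$ and $\psi\colon N\to\R^3$, and expressions such as $M\cap N$ and $\overline N$ refer to the images. A surface $M$ is recurrent, or parabolic, if every positive superharmonic function on it is constant. Equivalently (see \cite[Thm.5.1]{Gri}), there are compactly supported Lipschitz functions $\eta_j\colon M\to[0,1]$ such that
\begin{equation}\label{eq:cutoff}
\eta_j=1\ \text{ on any given compact set for $j$ large},\qquad \int_M|\nabla\eta_j|^2\to0 .
\end{equation}
Removing a closed discrete set preserves recurrence, so branch points may be allowed in Theorem \ref{thm:main}. For instance, it applies to any two non-constant conformal harmonic maps $\C\to\R^3$.

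A recurrent minimal surface may be non-proper and have unbounded curvature, see the Appendix of \cite{BJP}. Thus $N$ could accumulate on $M$ without touching it, and then the distance to $N$ gives no information. The main point of the proof is to exclude this. We show that an unstable piece of $M$ has a lens-shaped neighborhood which $N$ cannot enter without meeting $M$.

The method reaches some transient surfaces as well. Recall that $N$ is stochastically complete if its Brownian motion has infinite lifetime almost surely. In that case every bounded non-negative $C^2$ solution of $\triangle u\geq\lambda u$, with $\lambda>0$, vanishes. A complete surface has subexponential area growth if its geodesic balls about a fixed point satisfy $r^{-1}\log\Area(B_r)\to0$ as $r\to\infty$. Such surfaces are stochastically complete, and so are recurrent surfaces and properly immersed minimal surfaces, see \cite{Gri,PRS}.

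\begin{theorem}\label{thm:closure}
Let $M$ be a non-flat recurrent minimal surface and $N$ be a stochastically complete minimal surface, immersed in $\R^3$. Then $M\cap\overline N\neq\emptyset$. Moreover, $M\cap N\neq\emptyset$ provided that either
\begin{itemize}
\item[$a)$] $N$ is properly immersed, or
\item[$b)$] $N$ is complete and has subexponential area growth.
\end{itemize}
\end{theorem}

The first assertion sharpens Neel's theorem. Item $a)$ is the case which also follows from \cite{CM26}. Together with the earlier results we obtain a single statement for the three classes.

\begin{corollary}\label{cor:classes}
Let $M$ and $N$ be minimal surfaces immersed in $\R^3$, each of which is recurrent, or proper, or complete with bounded curvature. Then $M\cap N\neq\emptyset$ unless they lie in parallel planes.
\end{corollary}

Stochastic completeness is common to these three classes. One would therefore like to remove the closure in Theorem \ref{thm:closure} with no further hypothesis on $N$. This is impossible, even if $N$ is also complete.

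\begin{theorem}\label{thm:example}
Let $M$ be any properly embedded minimal surface of $\R^3$. There is a conformal minimal immersion of the unit disc into $\R^3\setminus M$ which is complete and stochastically complete.
\end{theorem}

When $M$ is a plane this was observed by Neel \cite[Sec.2.1]{Neel}. The case of interest here is a non-flat surface such as the catenoid, which belongs to all three classes of Corollary \ref{cor:classes}.

\begin{remark}
We do not control the area growth of the discs in Theorem \ref{thm:example}, and we do not know whether the growth condition in Theorem \ref{thm:closure} $b)$ is optimal.
\end{remark}

Finally, the proof of Theorem \ref{thm:main} can be applied to a surface and itself. This leads to the embedded Calabi--Yau problem, which asks when a complete embedded minimal surface is proper. Here embedded means injectively immersed. Properness is known for bounded curvature \cite{Rosenberg}, finite topology \cite{CM08}, positive injectivity radius \cite{MR06}, and finite genus with countably many ends \cite{MPR21}. The next result assumes nothing on the topology or the curvature.

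\begin{theorem}\label{thm:embedded}
An embedded recurrent minimal surface of $\R^3$ has finite area in every ball of $\R^3$. If it is complete, then it is proper.
\end{theorem}

Embeddedness is needed, by the examples in \cite{BJP}. Since the first assertion does not require completeness, it allows us to confirm a conjecture of Fontenele and Xavier \cite{FX}.

\begin{corollary}\label{cor:helicoid}
The image of an injective conformal minimal immersion $\C\to\R^3$ is a plane or a helicoid.
\end{corollary}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:closure}}\label{sec:main}

The argument has three steps. In the first we show that a non-flat recurrent surface $M$ meets $\overline N$. In the second we show that it cannot do so without meeting $N$. In the third we combine these facts and deal with flat surfaces.

\vspace{2mm}
\noindent{\bf Step 1: $M$ meets the closure of $N$.}
\vspace{2mm}

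\noindent Following White \cite{White}, we call a closed set $E\subset\R^3$ a \emph{$(2,0)$-set} if it has the following property. Whenever $g$ is $C^2$ near $y\in E$ and $g|_E$ has a local maximum at $y$, there is a plane $\Pi$ with $\Tr_\Pi\Hess g(y)\leq0$.

Suppose that the property fails for some $g$ and $y$. Subtract from $g$ a small multiple of $|\cdot-y|^2$, restrict it to a small open ball $B$ centered at $y$, and add a constant. We obtain $g\in C^2(\overline B)$ and $c>0$ such that
\begin{equation}\label{eq:fail}
g(y)>0,\qquad g<0\ \text{ on } E\cap\partial B,\qquad \Tr_\Pi\Hess g\geq c\ \text{ on $\overline B$ for every plane }\Pi .
\end{equation}
The last condition says that $\triangle g\geq c$ on any minimal surface in $B$.

\begin{lemma}\label{lem:closure}
The closure of a stochastically complete minimal surface $N$ is a $(2,0)$-set.
\end{lemma}

\begin{proof}
Otherwise \eqref{eq:fail} holds with $E=\overline N$. Let $u=(g\circ\psi)_+^3$ on $\psi^{-1}(B)$ and $u=0$ elsewhere. This function vanishes near $\psi^{-1}(\partial B)$, so it is $C^2$. It is bounded, not identically zero, and satisfies $\triangle u\geq (3c/\max g)\,u$. This contradicts stochastic completeness.
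\end{proof}

When $E$ is a proper minimal surface, the next lemma is due to Colding and Minicozzi \cite{CM26}. We need it for sets with no regularity, so we give a different proof, which moves both endpoints of a minimizing segment. It is close in spirit to the coupling in \cite{Neel}.

\begin{lemma}\label{lem:distance}
Let $E$ be a non-empty $(2,0)$-set, $M$ be a minimal surface disjoint from $E$, and $d=\dist(\varphi(\cdot),E)$. Then $\sqrt d$ is superharmonic on $M$, and if $d$ is constant then $M$ is flat. In particular, if $M$ is recurrent, then $d$ is constant and $M$ is flat.
\end{lemma}

\begin{proof}
Fix $q\in M$, and let $u$ be a $C^2$ function near $q$ with $u\leq d$ and $u(q)=d(q)=r>0$. Choose $y_0\in E$ with $|\varphi(q)-y_0|=r$. Put $e=(\varphi(q)-y_0)/r$, and let $P$ be the orthogonal projection onto $e^\perp$. We have
\begin{equation}\label{eq:twopoint}
u(x)-|\varphi(x)-y|\leq0\qquad\text{for $x$ near $q$ and $y\in E$},
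\end{equation}
with equality at $(q,y_0)$. Hence $\nabla u(q)$ is the projection of $e$ onto $T_qM$.

Take an orthonormal basis $v_1,v_2$ of $e^\perp$ and arbitrary vectors $\xi_1,\xi_2\in T_qM$. Let $S\colon\R^3\to T_qM$ be the linear map with $Sv_i=\xi_i$ and $Se=0$. For $y$ near $y_0$ define
\[
x(y)=\exp_q\big(S(y-y_0)\big),\qquad g(y)=u(x(y))-|\varphi(x(y))-y| .
\]
Then $g(y_0)=0$, $\nabla g(y_0)=e$, and $g\leq0$ on $E$ by \eqref{eq:twopoint}. For each $k>0$ the restriction of $g+kg^2$ to $E$ has a local maximum at $y_0$. So there is a plane $\Pi_k$ with
\[
\Tr_{\Pi_k}\Hess g(y_0)+2k\,|e^{\Pi_k}|^2\leq0,
\]
where $e^{\Pi_k}$ is the projection of $e$ onto $\Pi_k$. As $k\to\infty$ this forces $\Pi_k\to e^\perp$, and we get $\Tr_{e^\perp}\Hess g(y_0)\leq0$. Differentiating $g$ twice along $v_1$ and $v_2$, this inequality reads
\begin{equation}\label{eq:second}
\beta(\xi_1,\xi_1)+\beta(\xi_2,\xi_2)\leq\frac1r\sum_{i=1}^2|P\xi_i-v_i|^2,\qquad \beta=\Hess u(q)-\langle \mathrm{II}_q,e\rangle .
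\end{equation}
Here $\mathrm{II}$ is the vector-valued second fundamental form of $M$. By minimality, $\Tr\beta=\triangle u(q)$.

Choose an orthonormal basis $e_1,e_2$ of $T_qM$ with $e_1\perp e$, and set $\gamma=\sqrt{1-|\nabla u(q)|^2}$. We may take $v_1=e_1$ and $v_2$ with $Pe_2=\gamma v_2$. For $\xi_i=e_i/s$ and $s=(1+\gamma)/2$, inequality \eqref{eq:second} gives
\[
\triangle u(q)\leq\frac{(1-s)^2+(\gamma-s)^2}{r}=\frac{(1-\gamma)^2}{2r}\leq\frac{1-\gamma^2}{2r}=\frac{|\nabla u(q)|^2}{2u(q)} .
\]
That is, $\triangle\sqrt u\,(q)\leq0$. Thus the continuous function $\sqrt d$ is superharmonic in the viscosity sense, and hence in the usual sense \cite[Thm.1]{Ishii}.

If $d\equiv r$, take $u\equiv r$. Then $T_qM=e^\perp$, and the eigenvalues of $\beta$ are the principal curvatures $\kappa,-\kappa$ of $M$ at $q$. Let $v_1,v_2$ be the corresponding eigenvectors, $\xi_1=(1+s)v_1$ and $\xi_2=(1-s)v_2$. By \eqref{eq:second}, $4s\kappa\leq2s^2/r$ for every $s\in\R$. Therefore $\kappa=0$.
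\end{proof}

\noindent{\bf Step 2: $N$ does not accumulate on $M$.}
\vspace{2mm}

\noindent It is well known that when disjoint minimal graphs converge to a minimal surface, the limit carries a positive Jacobi field and so is stable; see \cite{FCS}, and \cite{MPR10} for laminations. In our situation $N$ need not split into graphs near $M$. We therefore work on $N$ itself, with a weighted version of the logarithmic test function of \cite{FCS}. Case $ii)$ below will be used in Section \ref{sec:embedded}.

\begin{lemma}\label{lem:lens}
Let $M$ be a non-flat recurrent minimal surface. Let $N$ be a minimal surface which is recurrent, or complete with subexponential area growth. Assume that either
\begin{itemize}
\item[$i)$] $M\cap N=\emptyset$, or
\item[$ii)$] $N=M$ and $\psi=\varphi$ is injective.
\end{itemize}
Then for every $p\in M$ there are a relatively compact set $D\subset M$ and a neighborhood $U\subset\R^3$ of $\varphi(p)$ such that $\psi(N)\cap U\subset\varphi(D)$.
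\end{lemma}

\begin{proof}
Both hypotheses imply the following property:
\begin{equation}\label{eq:nocross}
\begin{array}{c}
\text{if $\psi(q)=\varphi(x)$ and $V\subset M$ is a neighborhood of $x$,}\\
\text{then $\psi$ maps some neighborhood of $q$ into $\varphi(V)$.}
\end{array}
\end{equation}
This is all we use of them. Both \eqref{eq:nocross} and \eqref{eq:cutoff} persist when $M$, but not $N$, is replaced by a double cover. So we may assume that $M$ has a unit normal field $\nu$.

\vspace{1mm}
\noindent\emph{The lens.} Let $L=\triangle_M+|A|^2$ be the Jacobi operator of $M$. Since $M$ is not flat, the functions in \eqref{eq:cutoff} satisfy $\int|\nabla\eta_j|^2<\int|A|^2\eta_j^2$ for $j$ large. Hence there is a smooth, connected, relatively compact domain $D\ni p$ whose first Dirichlet eigenfunction $f_1>0$ satisfies $Lf_1=\lambda f_1$ with $\lambda>0$. By Hopf's lemma, $\nabla f_1\neq0$ on $\partial D$. It follows that
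\[
L(f_1+\delta f_1^2)=\lambda f_1+2\delta|\nabla f_1|^2+\delta(2\lambda-|A|^2)f_1^2
\]
is positive on $\overline D$ for small $\delta>0$. After scaling we have $f\in C^\infty(\overline D)$ and a constant $b>0$ with
\begin{equation}\label{eq:f}
0<f\leq1\ \text{ in } D,\qquad f=0\ \text{ on }\partial D,\qquad Lf\geq b\ \text{ on }\overline D .
\end{equation}

Let $\Phi(x,t)=\varphi(x)+t\nu(x)$. Fix $\varepsilon_0\in(0,1)$ such that $\Phi$ is a local diffeomorphism near $\overline D\times[0,\varepsilon_0]$. By compactness there is an $m$ such that every point of $\R^3$ has at most $m$ preimages in this set. We claim that, for some $\varepsilon>0$,
\begin{equation}\label{eq:claim}
\Phi(x,t)\notin\psi(N)\qquad\text{whenever } x\in D \text{ and } 0<t<\varepsilon f(x).
\end{equation}
Applying the claim to both $\nu$ and $-\nu$ proves the lemma, with $U=\Phi(\{x\in D,\ |t|<\varepsilon f(x)\})$ and $\varepsilon$ small.

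Consider the surface, possibly disconnected,
\[
\Sigma=\{(q,x,t)\in N\times D\times(0,\varepsilon_0)\colon \psi(q)=\Phi(x,t)\}.
\]
The projection $\Sigma\to N$ is a local diffeomorphism whose fibers have at most $m$ points, and we give $\Sigma$ the induced metric. The other projection is then an isometric minimal immersion of $\Sigma$ into $D\times(0,\varepsilon_0)$, endowed with the pull-back $dt^2+g_t$ of the Euclidean metric. We regard $t$, $f=f(x)$ and $|A|=|A|(x)$ as functions on $\Sigma$. Below, $\nabla$ and $\dv$ are taken on $\Sigma$, and $C$ denotes constants depending only on $D$, $f$ and $\varepsilon_0$.

\vspace{1mm}
\noindent\emph{A differential inequality.} Let $n$ be a local unit normal of $\Sigma$. Its component orthogonal to $\partial_t$ has length $|\nabla t|$. For a function $F(x,t)$, minimality gives $\triangle_\Sigma F=\overline\triangle F-\Hess F(n,n)$, where $\overline\triangle$ and $\Hess$ refer to $dt^2+g_t$. If $\pm\kappa$ are the principal curvatures of $M$, then
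\[
\overline\triangle t=-\frac{2\kappa^2t}{1-\kappa^2t^2}\leq-|A|^2t,\qquad \Hess t(\partial_t,\cdot)=0 .
\]
Since $f$ is constant along the $t$-lines, which are geodesics,
\[
\overline\triangle f=\triangle_{g_t}f\geq\triangle_Mf-Ct,\qquad \Hess f(\partial_t,\partial_t)=0 .
\]
Consequently,
\[
\triangle_\Sigma t\leq-|A|^2t+C|\nabla t|^2,\qquad \triangle_\Sigma f\geq\triangle_Mf-C(t+|\nabla t|).
\]
Put $\rho=t/f$. By \eqref{eq:f},
\[
\dv(f^2\nabla\rho)=f\triangle_\Sigma t-t\triangle_\Sigma f\leq-bt+C\big(f|\nabla t|^2+t^2+t|\nabla t|\big).
\]
Where $\rho\leq1$ we have $t\leq f\leq1$, and therefore
\[
t^2\leq\rho t,\qquad Ct|\nabla t|\leq\frac b4\,t+\frac{C^2}{b}f|\nabla t|^2,\qquad f|\nabla t|^2\leq2f^2|\nabla\rho|^2+C\rho t .
\]
The last inequality comes from $\nabla t=f\nabla\rho+\rho\nabla f$. Hence there is a constant $C_1$ such that
\[
\dv(f^2\nabla\rho)\leq-\Big(\frac{3b}{4}-C_1\rho\Big)t+C_1f^2|\nabla\rho|^2\qquad\text{on }\{\rho\leq1\}.
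\]
Fix $0<\varepsilon<\varepsilon_0$ with $C_1\varepsilon\leq\min\{b/4,1/2\}$, and let $w=\log(\varepsilon/\rho)$. On $\{w\geq0\}$ we obtain
\begin{equation}\label{eq:w}
\dv(f^2\nabla w)=-\frac{\dv(f^2\nabla\rho)}{\rho}+f^2|\nabla w|^2\geq\frac{f^2}{2}\big(b+|\nabla w|^2\big).
\end{equation}

\noindent\emph{A weighted Poincar\'e inequality on $N$.} Let $\eta$ be a compactly supported Lipschitz function on $N$, and let $\chi=\min\{w_+,1\}$. We check that $\chi\eta^2$ has compact support in $\Sigma$. Take a sequence $(q_k,x_k,t_k)\in\Sigma$ with $q_k$ in the support of $\eta$ and $t_k\leq\varepsilon f(x_k)$. A subsequence converges to some $(q,x,t)$ with $x\in\overline D$, $\psi(q)=\Phi(x,t)$ and $0\leq t\leq\varepsilon f(x)$. If $t>0$, then $f(x)>0$ and the limit lies in $\Sigma$. If $t=0$, choose a neighborhood $V\times(-\sigma,\sigma)$ of $(x,0)$ on which $\Phi$ is injective. By \eqref{eq:nocross}, $\Phi(x_k,t_k)=\psi(q_k)\in\Phi(V\times\{0\})$ for $k$ large. This forces $t_k=0$, which is impossible.

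We may thus multiply \eqref{eq:w} by $\chi\eta^2$ and integrate by parts. Since $\langle\nabla\chi,\nabla w\rangle\geq0$,
\begin{align*}
\frac12\int_\Sigma f^2\chi\,\eta^2\big(b+|\nabla w|^2\big)&\leq2\int_\Sigma f^2\chi\,|\eta||\nabla\eta||\nabla w|\\
&\leq\frac12\int_\Sigma f^2\chi\,\eta^2|\nabla w|^2+2\int_\Sigma f^2\chi\,|\nabla\eta|^2 .
\end{align*}
For $q\in N$ let $h(q)$ be the sum of $f^2\chi$ over the fiber of $\Sigma\to N$ above $q$. The function $h$ is lower semicontinuous, $0\leq h\leq m$, and we have proved that
\begin{equation}\label{eq:poincare}
b\int_Nh\,\eta^2\leq4\int_Nh\,|\nabla\eta|^2 .
\end{equation}

If $N$ is recurrent, its cut-off functions \eqref{eq:cutoff} give $h\equiv0$. If $N$ is complete, set $\mu(r)=\int_{B_r}h$ and take $\eta=\min\{1,(r+1-\dist_N(o,\cdot))_+\}$, where $o$ is the center of the balls $B_r$. Then \eqref{eq:poincare} gives
\[
\mu(r+1)\geq(1+b/4)\,\mu(r).
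\]
Since $\mu(r)\leq m\Area(B_r)$, subexponential growth again forces $h\equiv0$. In both cases $w\leq0$ on $\Sigma$, which is \eqref{eq:claim}.
\end{proof}

\noindent{\bf Step 3: Conclusion.}
\vspace{2mm}

\noindent The first assertion of Theorem \ref{thm:closure} follows from Lemmas \ref{lem:closure} and \ref{lem:distance}. It implies item $a)$, because a proper surface has closed image.

Now let $M$ be non-flat and recurrent, and let $N$ be recurrent, or complete with subexponential area growth. If $M\cap N=\emptyset$, then Lemma \ref{lem:lens} gives $M\cap\overline N=\emptyset$, against what we have just proved. This yields item $b)$. By symmetry, it also yields Theorem \ref{thm:main} unless both surfaces are flat.

Let $M$ be recurrent and contained in a plane $\mathcal P$. Then $\varphi(M)$ is open in $\mathcal P$, and its complement contains no segment. Indeed, the complement of a segment in $\mathcal P$ carries a non-constant bounded harmonic function, which would pull back to $M$. So $\varphi(M)$ meets every line of $\mathcal P$ in an open dense subset of that line. Two flat recurrent surfaces therefore intersect as soon as their planes share a line. This completes the proof of Theorem \ref{thm:main}. \qed

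\vspace{2mm}

For Corollary \ref{cor:classes}, the cases not involving recurrence are in \cite{HM,BJO,Rosenberg}. By Theorems \ref{thm:BJP}, \ref{thm:main} and \ref{thm:closure}, it only remains to consider a recurrent $M$ lying in a plane $\mathcal P$ and a proper $N$ disjoint from $M$. By Lemma \ref{lem:distance}, the distance to $N$ is a positive constant on $M$, and by density on $\mathcal P$. So $N$ lies on one side of $\mathcal P$, and it is a parallel plane by \cite{HM}. \qed

\section{Proof of Theorem \ref{thm:example}}\label{sec:example}

Let $\Omega=\R^3\setminus M$, let $\D$ be the open unit disc and $\T=\partial\D$. Denote by $\mathcal X$ the set of conformal minimal immersions $X$, defined near $\overline\D$, with $X(\overline\D)\subset\Omega$. We shall repeatedly push the boundary of a disc along small discs parallel to $M$. The pushes have a definite size, and this prevents Brownian motion on the limit surface from converging in $\R^3$.

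\vspace{2mm}
\noindent{\bf Step 1: Discs of definite size.}
\vspace{2mm}

\noindent There is a non-increasing function $\delta\colon[0,\infty)\to(0,\infty)$ such that every $x\in\Omega$ is the center $G(0)$ of some $G\in\mathcal X$ with
\begin{equation}\label{eq:size}
|G-x|\geq\delta(|x|)\qquad\text{on }\T .
\end{equation}
By compactness, it suffices to find a uniform positive lower bound for $x\in\Omega$ near a given $y\in\R^3$. If $y\in\Omega$, flat discs will do. If $y\in M$, choose orthonormal coordinates $(x',x_3)$ centered at $y$ and $a>0$ such that the part of $M$ in the cylinder $\{|x'|<3a,\ |x_3|<3a\}$ is the graph of a function $v$ over $\{|x'|<3a\}$, with $|v|<a$. Let $x=(x',x_3)\in\Omega$ with $|x'|<a$ and $|x_3|<a$. The graph of $v+x_3-v(x')$ over the closed disc of center $x'$ and radius $a$ is minimal, passes through $x$ and misses $M$. Its boundary is real analytic, so a conformal parametrization centered at $x$ belongs to $\mathcal X$. It satisfies $|G-x|\geq a$ on $\T$.

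\vspace{2mm}
\noindent{\bf Step 2: Pushing the boundary.}
\vspace{2mm}

\noindent The deformation below is the Riemann--Hilbert construction of \cite{AF} and \cite[Lem.3.1]{ADFL}, which we reproduce in the form that we need. We also use \cite[Thm.1.1]{ADFL}: every conformal minimal immersion $\overline\D\to\R^3$ of class $C^1$ is a uniform limit on $\overline\D$ of continuous maps whose restrictions to $\D$ are complete conformal minimal immersions.

\begin{lemma}\label{lem:RH}
Given $X\in\mathcal X$, $r\in(0,1)$, $\varepsilon>0$ and $\ell>0$, there is $Y\in\mathcal X$ such that
\begin{itemize}
\item[$1)$] $|Y-X|<\varepsilon$ on $r\overline\D$,
\item[$2)$] $|Y-X|\geq\frac12\delta(|X|+1)$ on $\T$, outside a set of measure less than $\varepsilon$,
\item[$3)$] the distance from $0$ to $\T$ in the metric induced by $Y$ exceeds $\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Q(u,v)=(u^2-v^2,\,i(u^2+v^2),\,2uv)$. The conformal minimal immersions defined near $\overline\D$ are the maps $x_0+\re\int_0^zQ(s)$ with $s$ holomorphic and taking values in $\C^2\setminus\{0\}$. Write $X$ in this way, with spinor $s$.

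By Step 1 and compactness, $\T$ is a union of finitely many non-overlapping closed arcs $I_i$, to which correspond discs $\Gamma_i(\xi)=\re\int_0^\xi Q(s_i)$ such that, for all $\zeta\in I_i$,
\[
X(\zeta)+\Gamma_i(\overline\D)\subset\Omega,\qquad |\Gamma_i|\geq\delta(|X(\zeta)|+1)\ \text{ on }\T .
\]
Choose a continuous $a\colon\T\to[0,1]$ which vanishes at the endpoints of the arcs and equals $1$ outside a set of measure less than $\varepsilon$. For $\zeta\in I_i$ and $\xi\in\overline\D$ put
\[
H(\zeta,\xi)=a(\zeta)\,s_i\big(a(\zeta)^2\xi\big),\qquad \Gamma(\zeta,\xi)=\re\int_0^\xi Q(H(\zeta,\sigma))\,d\sigma .
\]
Then $\Gamma(\zeta,\xi)=\Gamma_i(a(\zeta)^2\xi)$, and hence
\begin{equation}\label{eq:Gamma}
\begin{array}{ll}
X(\zeta)+\Gamma(\zeta,\xi)\in\Omega&\text{ for }\zeta\in\T,\ \xi\in\overline\D,\\[1mm]
|\Gamma(\zeta,\xi)|>\frac34\delta(|X(\zeta)|+1)&\text{ for }a(\zeta)=1,\ \xi\in\T .
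\end{array}
\end{equation}
The map $H$ is continuous on $\T\times\overline\D$ and holomorphic in $\xi$. By Fej\'er's theorem it is a uniform limit of polynomials in $\zeta$, $\zeta^{-1}$ and $\xi$. Replace $H$ by such a polynomial, close enough for the new $\Gamma$ to satisfy \eqref{eq:Gamma}. Writing $Q(H)=\sum c_{jk}\zeta^j\xi^k$, we have
\[
\Gamma(z,\xi)=\re\sum \frac{c_{jk}}{k+1}\,z^j\xi^{k+1},
\]
which makes sense for all $z\neq0$. For $n$ large the map
\[
\tilde s_n(z)=s(z)+\sqrt{2n+1}\,z^nH(z,z^{2n+1})
\]
is holomorphic near $\overline\D$. Let $Y_n=X(0)+\re\int_0^zQ(\tilde s_n)$, and expand the quadratic map $Q$. The mixed term is bounded by $C\sqrt n\,|z|^{n-l}$, with $C$ and $l$ independent of $n$, so its integral is $O(n^{-1/2})$. The term which is quadratic in $H$ integrates to
\[
\sum c_{jk}\,\frac{2n+1}{j+(k+1)(2n+1)}\,z^{j+(k+1)(2n+1)} .
\]
It follows that
\[
Y_n(z)-X(z)-\Gamma(z,z^{2n+1})\to0\qquad\text{uniformly on }\overline\D .
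\]

Choose $r'\in(r,1)$ such that the points $X(z)+\Gamma(z,\xi)$, with $r'\leq|z|\leq1$ and $|\xi|\leq1$, form a compact subset of $\Omega$. On $r'\overline\D$ we have $\Gamma(z,z^{2n+1})\to0$ uniformly. So for $n$ large $Y_n(\overline\D)\subset\Omega$, and $Y_n$ satisfies $1)$, as well as $2)$ with $\frac23$ in place of $\frac12$. The image of $\tilde s_n$ has measure zero in $\C^2$. Adding a small constant vector to $\tilde s_n$ we remove its zeros, and then $Y_n\in\mathcal X$.

Finally, approximate $Y_n$ uniformly on $\overline\D$ by a continuous map $\widetilde Y$ which is a complete conformal minimal immersion of $\D$. If the approximation is good enough and $\varrho<1$ is close to $1$, then $Y(z)=\widetilde Y(\varrho z)$ has all the required properties.
\end{proof}

\noindent{\bf Step 3: The limit surface.}
\vspace{2mm}

\noindent Let $Z_t$ be planar Brownian motion starting at $0$. Let $\tau(r)$ be its hitting time of the circle $|z|=r$, and let $\zeta=Z_{\tau(1)}$, which is uniformly distributed on $\T$. Starting from any $X_0\in\mathcal X$, we construct $X_k\in\mathcal X$ and radii $r_k\uparrow1$ by induction.

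Suppose that the distance from $0$ to $\T$ induced by $X_k$ exceeds $k$. Choose $r_k$ so close to $1$ that the same is true of the distance from $0$ to $r_k\T$, and that
\[
\mathbb P\big(|X_k(Z_{\tau(r_k)})-X_k(\zeta)|>2^{-k}\big)<2^{-k}.
\]
Let $X_{k+1}$ be given by Lemma \ref{lem:RH}, applied to $X_k$ with $r=(1+r_k)/2$, $\ell=k+1$ and $\varepsilon=\varepsilon_k\leq2^{-k}$. If the $\varepsilon_k$ decrease fast enough, the harmonic maps $X_k$ converge smoothly on compact subsets of $\D$ to a map $X$ which satisfies, on each $r_k\overline\D$,
\[
X\in\Omega,\qquad |X-X_k|<2^{-k},\qquad |dX|\geq\tfrac12|dX_k| .
\]
Thus $X\colon\D\to\Omega$ is a complete conformal minimal immersion. By the Borel--Cantelli lemma, almost surely we have, for all large $k$,
\begin{equation}\label{eq:BC}
|X(Z_{\tau(r_k)})-X_k(\zeta)|\leq2^{1-k},\qquad |X_{k+1}(\zeta)-X_k(\zeta)|\geq\tfrac12\delta(|X_k(\zeta)|+1).
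\end{equation}

Let $\lambda|dz|$ be the metric induced by $X$. Its Brownian motion is a time change of $Z$, with lifetime $T=\int_0^{\tau(1)}\lambda^2(Z_t)\,dt$. The coordinates of $X(Z_t)$ are local martingales whose total quadratic variations add up to $2T$. So $X(Z_t)$ converges in $\R^3$ as $t\uparrow\tau(1)$, almost surely on the event $\{T<\infty\}$. On this event the first inequality in \eqref{eq:BC} shows that $X_k(\zeta)$ converges, and then the second one bounds its increments away from zero. Hence $T=\infty$ almost surely, and $X$ is stochastically complete. \qed

\section{Proof of Theorem \ref{thm:embedded} and Corollary \ref{cor:helicoid}}\label{sec:embedded}

Let $\varphi\colon M\to\R^3$ be an injective recurrent minimal immersion, and let $E$ be the closed set of points $y\in\R^3$ such that $\Area(\varphi^{-1}(U))=\infty$ for every neighborhood $U$ of $y$. We have to show that $E=\emptyset$. This is clear if $M$ is flat, so assume that it is not. Case $ii)$ of Lemma \ref{lem:lens} and injectivity show that every point of $\varphi(M)$ has a neighborhood whose preimage is relatively compact. Hence $M\cap E=\emptyset$, and by Lemma \ref{lem:distance} it suffices to prove the following fact. It is a variant, for recurrent surfaces, of White's theorem on area blow-up sets \cite{White}.

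\begin{lemma}
The set $E$ is a $(2,0)$-set.
\end{lemma}

\begin{proof}
Otherwise there are $y\in E$, $B$, $g$ and $c$ as in \eqref{eq:fail}. The compact set $\{g\geq0\}\cap\partial B$ misses $E$. So there is a smaller concentric open ball $B'$ such that the compact set $K=\{g\geq0\}\cap(\overline B\setminus B')$ misses $E$ too. In particular, $\varphi^{-1}(K)$ has finite area.

Choose $\vartheta\in C_c^\infty(B)$ with $\vartheta=1$ on $B'$. On $\varphi^{-1}(B)$ put $u=(g\circ\varphi)_+$ and $\theta_j=\eta_j\cdot(\vartheta\circ\varphi)$, with $\eta_j$ as in \eqref{eq:cutoff}. Multiplying $\triangle(g\circ\varphi)\geq c$ by $\theta_j^2u$ and integrating by parts,
\begin{align*}
c\int\theta_j^2u&\leq-\int\theta_j^2|\nabla u|^2-2\int\theta_ju\,\langle\nabla\theta_j,\nabla u\rangle\leq\int u^2|\nabla\theta_j|^2\\
&\leq C\int_M|\nabla\eta_j|^2+C\Area(\varphi^{-1}(K)),
\end{align*}
where $C$ does not depend on $j$. Letting $j\to\infty$, we see that $u$ is integrable on $\varphi^{-1}(B')$. Since $g(y)>0$, the preimage of some neighborhood of $y$ has finite area. This contradicts $y\in E$.
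\end{proof}

Therefore $E=\emptyset$, and the preimage of every ball has finite area.

Suppose now that $M$ is complete, and let $V(r)$ be the area of the geodesic ball $B_r(p)$. The function $|\varphi-\varphi(p)|^2$ has Laplacian $4$, and its gradient has length at most $2r$ on $B_r(p)$. Hence $2V(r)\leq rV'(r)$ for almost every $r$, which gives the standard bound $V(1)\geq\pi$. If $\varphi$ were not proper, there would be a divergent sequence $p_k\in M$ with $\varphi(p_k)$ bounded. Along a subsequence the balls $B_1(p_k)$ are disjoint, and all of them are mapped into one ball of $\R^3$. Its preimage would have infinite area, a contradiction. This proves Theorem \ref{thm:embedded}. \qed

\vspace{2mm}

To prove Corollary \ref{cor:helicoid}, let $\varphi\colon\C\to\R^3$ be an injective conformal minimal immersion, with induced metric $\lambda|dz|$. This metric is recurrent, and we claim that it is complete. If not, there is a divergent path of finite length, and $|\varphi|<R$ along it for some $R$. Every large circle $|z|=r$ meets this path. By Liouville's theorem and the maximum principle, every large circle also contains a point where $|\varphi|>R+1$. So the part $C_r$ of the circle on which $|\varphi|\leq R+1$ has length at least $1$ in the induced metric. By the Cauchy--Schwarz inequality,
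\[
\int_{C_r}\lambda^2\,|dz|\geq\frac1{2\pi r}\qquad\text{for all large } r .
\]
Integrating in $r$, we find that $\{|\varphi|\leq R+1\}$ has infinite area, against Theorem \ref{thm:embedded}.

Thus $\varphi$ is complete, and by Theorem \ref{thm:embedded} it is proper. By the theorem of Meeks and Rosenberg \cite{MR05}, a properly embedded simply connected minimal surface of $\R^3$ is a plane or a helicoid. \qed

\end{document}
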